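\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.1cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Nm}{N}
\renewcommand{\leq}{\leqslant}
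\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Linear growth for intersections of two quadrics]{Linear growth for intersections of two quadrics\\ in $\PP^6$ containing a conic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth intersection of two quadrics in $\PP^6$ over a number field has $O(B^{3+\ve})$ rational points of height at most $B$, provided that it contains a conic. This is the bound conjectured by Batyrev and Manin. Every smooth intersection of two quadrics in $\PP^6$ satisfies the hypothesis over a quadratic extension of the ground field.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a number field and let $X\subset\PP^6$ be a smooth complete intersection
\begin{equation}\label{eq:X}
Q_1(x_1,\dots,x_7)=Q_2(x_1,\dots,x_7)=0,
\end{equation}
where $Q_1,Q_2$ are quadratic forms over $k$. Then $X$ is a Fano fourfold of Picard rank $1$, with $-K_X=\mathcal{O}_X(3)$. Write $H$ for the usual multiplicative height relative to $k$, and put
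\[
N(X,B)=\#\{x\in X(k): H(x)\leq B\}.
\]
As $H^3$ is an anticanonical height, the linear growth conjecture of Batyrev and Manin~\cite{BM} asserts that
\begin{equation}\label{eq:conj}
N(X,B)=O_{\ve,X}(B^{3+\ve})
\end{equation}
for every $\ve>0$, at least once a proper closed subset has been discarded. The refinement due to Peyre~\cite{Peyre} leads one to expect an asymptotic formula of order $B^3$, outside a thin set, whenever $X(k)\neq\emptyset$.

For smooth pairs of quadratic forms in $n$ variables over $\QQ$, the circle method gives an asymptotic formula of order $B^{n-4}$ if $n$ is large enough. Birch~\cite{Birch} required $n\geq 13$. This was lowered to $n\geq 11$ by Munshi~\cite{Munshi}, and to $n\geq 10$ by Li, Rydin Myerson and Vishe~\cite{LRMV}. Kim and Yeon~\cite{KY} have recently reached $n\geq 9$, a range that Cook~\cite{Cook} had obtained for diagonal forms. Over an arbitrary number field, Molla~\cite{Molla} treats $n\geq 11$. The case $n=7$ lies beyond the square-root barrier, since the expected number of solutions is smaller than $B^{n/2}$. For $k=\QQ$, Salberger's dimension growth theorem~\cite{Sal} gives $N(X,B)\ll_{\ve} B^{4+\ve}$, and H\"older's inequality gives the exponent $\frac72+\ve$ when the forms are diagonal.

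We say that $X$ \emph{contains a conic} if it contains a plane curve of degree $2$ defined over $k$. The curve may be singular or non-reduced, and it need not have a rational point. It is equivalent to ask that
\begin{equation}\label{eq:hyp}
\text{some nonzero form in $kQ_1+kQ_2$ vanishes on a $3$-dimensional subspace of $k^7$.}
\end{equation}
This is a familiar condition in the arithmetic of two quadrics. Salberger proved the Hasse principle for smooth intersections of two quadrics of dimension at least $3$ that contain a conic (see~\cite{CT}), and in $\PP^6$ the condition has only very recently been removed~\cite{HP6}. For quartic del Pezzo surfaces with a conic bundle structure, linear growth was proved by Browning and Swarbrick Jones~\cite{BSJ}, building on ideas of Salberger. Browning and Sofos~\cite{BS} then found the exact order of magnitude over $\QQ$. We shall establish linear growth in dimension $4$.

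\begin{theorem}\label{thm:main}
Let $X\subset\PP^6$ be a smooth complete intersection of two quadrics over a number field $k$, and assume that $X$ contains a conic. Let $\ve>0$. Then
\[
N(X,B)\ll_{\ve,X} B^{3+\ve}.
\]
\end{theorem}

No points need to be removed in this estimate. The exponent $3$ cannot be lowered in general, since $X$ may contain a plane defined over $k$. We are not aware of any smooth $X\subset \PP^6$ with $X(k)\neq\emptyset$ for which \eqref{eq:conj} appears in the literature.

The hypothesis places a condition on only one member of the pencil. For example, the system
\[
x_1^2+x_2^2+x_3^2+x_4^2=x_5^2+x_6^2+x_7^2,\qquad Q_2(x_1,\dots,x_7)=0
\]
has $O_{\ve,Q_2}(B^{3+\ve})$ solutions in integers $|x_i|\leq B$, for every rational quadratic form $Q_2$ making the intersection smooth of codimension $2$. Nor does the hypothesis restrict the geometric isomorphism class of $X$, as the second part of the following result shows.

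\begin{corollary}\label{cor:main}
Let $X\subset\PP^6$ be any smooth complete intersection of two quadrics over a number field $k$.
\begin{enumerate}
\item If $X$ contains a line defined over $k$, then \eqref{eq:conj} holds.
\item There is a quadratic extension $k_0/k$ such that $N(X_K,B)\ll_{\ve,X,K}B^{3+\ve}$ for every number field $K\supset k_0$ and every $\ve>0$, with heights taken relative to $K$.
\end{enumerate}
\end{corollary}

Thus the Batyrev--Manin bound holds for every fourfold \eqref{eq:X} over all sufficiently large number fields. Our method does not decide \eqref{eq:conj} over a field where \eqref{eq:hyp} fails, and it does not give an asymptotic formula.

\subsection*{Outline of the paper}

We cover the points of bounded height by planes of small height and count on the resulting conics. This technique has been applied to quadric surfaces by Browning~\cite{Br}, by Browning and Heath-Brown~\cite{BHB}, and by Browning and Verzobio~\cite{BV}. A general plane in $\PP^6$ meets $X$ in a finite set, so we only use planes lying on the quadric supplied by \eqref{eq:hyp}. In Section~\ref{sec:prelim} we parametrise them by split octonions $s$ of norm zero. The plane attached to $s$ passes through $x$ precisely when $s$ lies in a certain $4$-dimensional space of height about $H(x)^2$. By Minkowski's theorem we may take $s$ of size $O(B^{1/2})$, which leaves $O(B^{3+\ve})$ planes.

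It remains to show that each plane contributes $O(B^\ve)$ points on average. We do this by induction on $B$, which spares us any study of the discriminants of the conics. Let $I(B)$ be a weighted count of the incident pairs $(x,s)$, and let $R\geq1$. Reducing the height of $x$ by a factor $R$ along a smooth conic costs a factor of about $R$, as we prove in Section~\ref{sec:dilation}. Reducing the size of $s$ by a factor $R^{1/2}$, with $x$ fixed, then costs $R^2$. This compares $I(B)$ with $R^3I(B/R)$. Along a line the first step costs $R^2$, and we make up for this by examining the surface of singular conics through a given point. These estimates occupy Section~\ref{sec:main}. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:end}.

\subsection*{Notation}

Let $d=[k:\QQ]$, let $\fo$ be the ring of integers of $k$, and let $\sigma$ run over the $d$ embeddings of $k$ in $\CC$. For $\x\in k^n$ we set
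\[
|\x|_\sigma=\max_i|\sigma x_i|,\qquad \|\x\|=\max_\sigma|\x|_\sigma^{\,d}.
\]
Thus there are $O(S^n)$ vectors $\x\in\fo^n$ with $\|\x\|\leq S$, for $S\geq1$. If $\x$ represents $x\in\PP^{n-1}(k)$ and its coordinates generate the ideal $\fa$, then $H(x)=(\Nm\fa)^{-1}\prod_\sigma|\x|_\sigma$. The height $H(W)$ of a subspace $W\subset k^n$ is the height of its Pl\"ucker point. All implied constants may depend on $k$, $X$ and $\ve$. They never depend on the parameters $B,R,S,T$.

\section{Dilation estimates for lines and conics}\label{sec:dilation}

We shall use three standard facts, for which we refer to \cite[\S 13.4]{Serre}, \cite[Chapter V]{Lang} and \cite[Theorem 1]{Schmidt}, respectively.

\begin{itemize}
\item[(H1)] Each $x\in\PP^{n-1}(k)$ has a representative $\x\in\fo^n$ such that $|\x|_\sigma\asymp H(x)^{1/d}$ for all $\sigma$, and whose coordinate ideal divides a positive integer $m_0$ depending only on $k$.
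\item[(H2)] Given a fractional ideal $\fa$ and positive numbers $r_\sigma=r_{\bar\sigma}$, the number of nonzero $\lambda\in\fa$ with $|\sigma\lambda|\leq r_\sigma$ for all $\sigma$ is $O((\Nm\fa)^{-1}\prod_\sigma r_\sigma)$.
\item[(H3)] For a subspace $W\subset k^n$, the lattice $W\cap\fo^n$ has covolume $\asymp H(W)$ in $W\otimes_\QQ\RR$.
\end{itemize}

We also need the following well-known packing bound.

\begin{lemma}\label{lem:pack}
Let $\Lambda\subset\RR^m$ be a discrete subgroup and let $\mathcal{K}\subset\RR^m$ be a compact convex body, symmetric about the origin. For $\tau\geq1$, we have
\[
\#(\Lambda\cap\tau \mathcal{K})\leq(4\tau+1)^m\,\#(\Lambda\cap \mathcal{K}).
\]
\end{lemma}

\begin{proof}
Work with the norm whose unit ball is $\mathcal{K}$, and take a maximal set of points in $\tau \mathcal{K}$ with mutual distances exceeding $\frac12$. A comparison of volumes shows that it has at most $(4\tau+1)^m$ elements. The balls of radius $\frac12$ about these points cover $\tau \mathcal{K}$. On taking differences, we see that each ball contains at most $\#(\Lambda\cap \mathcal{K})$ points of $\Lambda$.
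\end{proof}

For a subspace $W\subset k^n$ and $S>0$, let
\[
n(W;S)=\#\{\x\in W\cap\fo^n:\|\x\|\leq S\},
\]
the zero vector being included.

\begin{lemma}\label{lem:lattice}
Let $W\subset k^n$ have dimension $r\geq1$, where $n\leq 8$.
\begin{enumerate}
\item For $T\geq1$ we have $n(W;TS)\ll T^r n(W;S)$.
\item There is a nonzero $\x\in W\cap\fo^n$ with $\|\x\|\ll H(W)^{1/r}$.
\item If $W$ is spanned by vectors $\x\in\fo^n$ with $\|\x\|\ll S$, then $n(W;S)\ll S^r/H(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma~\ref{lem:pack} with $m=rd$ and $\tau=T^{1/d}$. Part (2) follows from (H3) and Minkowski's theorem. In part (3), multiplying the spanning vectors by a fixed $\ZZ$-basis of $\fo$ produces $rd$ independent lattice vectors of length $O(S^{1/d})$. The lattice therefore has a fundamental domain of diameter $O(S^{1/d})$, and we compare volumes using (H3).
\end{proof}

It will be important to give extra weight to points of small height. For $V\subset\PP^6$ and $B>0$, we define
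\[
M(V;B)=\sum_{\substack{x\in V(k)\\ H(x)\leq B}}\frac{B}{H(x)}.
\]

\begin{lemma}\label{lem:line}
Let $V\subset\PP^6$ be a point or a line defined over $k$. For $R\geq1$, we have
\[
M(V;B)\ll R^2\bigl(1+M(V;B/R)\bigr),
\]
uniformly in $V$.
\end{lemma}

\begin{proof}
Write $V=\PP(W)$. By (H1), there is a constant $\kappa\geq1$ such that any point with $H(x)\leq B$ has at least $B/H(x)$ representatives $\x\in\fo^7$ with $\|\x\|\leq \kappa B$. By (H2), a point has $O(B/H(x))$ integral representatives with $\|\x\|\leq B$, and it has none if $H(x)>B$. Hence Lemma~\ref{lem:lattice}(1) gives
\[
M(V;B)\leq n(W;\kappa B)\ll R^2n(W;B/R)\ll R^2\bigl(1+M(V;B/R)\bigr).\qedhere
\]
\end{proof}

On a smooth conic the factor $R^2$ can essentially be replaced by $R$. As in \cite{BHB,BV}, the proof covers the points by a small number of lattices and convex bodies. Here the covering is carried out on the parameters of the conic, so that every lattice point gives back a point of the conic.

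\begin{lemma}\label{lem:conic}
Fix a quadratic form $Q'\in\fo[x_1,\dots,x_7]$. Let $T\geq2$ and let $\Pi\subset k^7$ be a $3$-dimensional subspace with $H(\Pi)\leq T$, such that $Q'$ cuts out a smooth conic $C$ in $\PP(\Pi)$. For $1\leq R\leq B\leq T$, we have
\[
M(C;B)\ll_{\ve,Q'} T^\ve R\bigl(1+M(C;B/R)\bigr).
\]
\end{lemma}

\begin{proof}
The points of height at most $B/R$ contribute exactly $R\,M(C;B/R)$. It remains to treat those with $B/R<H(x)\leq B$, and we may assume that there is one. Represent it by a vector $\x_0$ as in (H1). By Cramer's rule we can complete $\x_0$ to a basis $\x_0,\y_1,\y_2\in\fo^7$ of $\Pi$, with $\|\y_i\|\leq T^{O(1)}$. For $\bu=(u_1,u_2)$, put $\y=u_1\y_1+u_2\y_2$ and
\[
\q(\bu)=(q_1(\bu),\dots,q_7(\bu))=Q'(\y)\x_0-\bigl(\y\cdot\nabla Q'(\x_0)\bigr)\y.
\]
This defines an isomorphism $\PP^1\to C$. The forms $q_i$ have integral coefficients of size $T^{O(1)}$, and they span the space of binary quadratic forms. Let $\Delta$ be a nonzero $3\times3$ minor of their coefficient matrix. Then $\Delta u_1^2$ and $\Delta u_2^2$ are linear combinations of the $q_i$, with integral coefficients of size $T^{O(1)}$.

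It follows that each $x\in C(k)$ with $H(x)\leq B$ comes from a point of $\PP^1(k)$ of height $T^{O(1)}$. Choose a representative $\bu\in\fo^2$ of the latter as in (H1). The ideal $\fd$ generated by the $q_i(\bu)$ then divides $\Delta m_0^2$. Let $\rho_\sigma$ be the integral power of $2$ such that $\rho_\sigma/2<|\q(\bu)|_\sigma\leq\rho_\sigma$. We have $\rho_\sigma\leq T^{O(1)}$ and $\prod_\sigma\rho_\sigma\geq1$, so that $\rho_\sigma\geq T^{-O(1)}$ as well. By the divisor bound, there are $O(T^\ve)$ possibilities for $\fd$ and $(\rho_\sigma)$. We fix one, and put
\[
A=(\Nm\fd)^{-1}\prod_\sigma\rho_\sigma.
\]
The associated points satisfy $H(x)\leq A\leq2^dH(x)$. Thus they have weight $O(B/A)$, and we may assume that $A\geq B/R$. After redefining $\ve$, it suffices to show that the number of associated vectors $\bu$ is
\begin{equation}\label{eq:goal}
\ll T^\ve\,\frac{AR}{B}\bigl(1+M(C;B/R)\bigr).
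\end{equation}

In the next two paragraphs we ignore any $q_i$ that vanishes identically. Suppose that $\fp^j$ exactly divides $\fd$, with $j\geq1$, and extend the normalised valuation $v_\fp$ to $\bar k$. By Gauss's lemma we can write $q_i=LL'$ over an extension of $k$ of degree at most $2$, where the coefficients of the linear forms $L,L'$ have non-negative valuation. With $a=\min\{v_\fp(L(\bu)),j\}\in\frac12\ZZ$, we have
\[
v_\fp(L(\bu))\geq a,\qquad v_\fp(L'(\bu))\geq j-a.
\]
There are at most $2j+1$ values of $a$. Once $a$ is fixed for every $i$ and every $\fp\mid\fd$, these inequalities define a subgroup $\Lambda\subset\fo^2$, on the whole of which the $q_i$ take values in $\fd$. The number of subgroups that arise is at most $\prod_{\fp^j\|\fd}(2j+1)^7\ll T^\ve$.

Next, for each $i$ and $\sigma$, write $\sigma q_i=LL'$ over $\CC$, with coefficients of size $T^{O(1)}$. There is a constant $\gamma$ such that $|\bu|_\sigma$, $|L(\sigma\bu)|$, $|L'(\sigma\bu)|$ and $\rho_\sigma^{-1}$ are all at most $T^\gamma$. Let $\alpha$ be the least integral power of $2$ with $\alpha\geq\max\{|L(\sigma\bu)|,T^{-2\gamma}\}$. Whichever term gives the maximum, we have
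\[
|L(\sigma\bu)|\leq\alpha,\qquad |L'(\sigma\bu)|\leq2\rho_\sigma/\alpha,\qquad |\bu|_\sigma\leq T^\gamma.
\]
There are $O(\log T)$ values of $\alpha$. Once $\alpha$ is fixed for every $i$ and $\sigma$, these inequalities define a compact symmetric convex body $\mathcal{K}\subset k^2\otimes_\QQ\RR$, on the whole of which $|\q|_\sigma\leq2\rho_\sigma$. We have now covered our vectors $\bu$ by $O(T^\ve)$ sets $\Lambda\cap \mathcal{K}$.

Define $\tau\geq1$ by $\tau^{2d}=2^dAR/B$, and let $\bu\in\Lambda\cap\tau^{-1}\mathcal{K}$ be nonzero. Then $\q(\bu)$ has coordinates in $\fd$ and $|\q(\bu)|_\sigma\leq2\rho_\sigma/\tau^2$. It therefore represents a point $x\in C(k)$ with $H(x)\leq2^dA/\tau^{2d}=B/R$. Given this point, take a representative $\x$, with coordinate ideal $\fa$. Then $\q(\bu)=\lambda\x$, where
\[
\lambda\in\fd\fa^{-1},\qquad 0<|\sigma\lambda|\leq\frac{2\rho_\sigma}{\tau^2|\x|_\sigma}.
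\]
By (H2) there are $O(B/(RH(x)))$ such $\lambda$, and each determines $\bu$ up to sign. Hence $\#(\Lambda\cap\tau^{-1}\mathcal{K})\ll1+M(C;B/R)$. An application of Lemma~\ref{lem:pack} with $m=2d$ now gives \eqref{eq:goal}.
\end{proof}

\section{Covering by planes: preliminaries}\label{sec:prelim}

From now on $X$ is as in Theorem~\ref{thm:main}. We recall some of its geometry from \cite{Reid}. The general form in the pencil is nonsingular, every nonzero form in it has rank at least $6$, and the vertices of the singular quadrics do not lie on $X$. Over $\bar k$ there are only finitely many planes in $X$. Moreover, the Lefschetz theorem shows that the degree of any threefold in $X_{\bar k}$ is divisible by $4$.

Let $Z\subset X$ be the union of the planes in $X$ that are defined over $k$, and put $U=X\setminus Z$. Fix a form $Q$ as in \eqref{eq:hyp}. If $Z\neq\emptyset$ then every form in the pencil is admissible, and we insist that $Q$ be nonsingular. Choose $Q'$ with coefficients in $\fo$, so that $X$ is given by $Q=Q'=0$.

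\subsection{Planes and octonions}

Let $\OO$ be the split octonion algebra over $k$. We identify $\OO$ with $k^8$ by writing its elements as Zorn matrices, with scalars on the diagonal and vectors of $k^3$ off it. The product is
\begin{equation}\label{eq:zorn}
\begin{pmatrix}\alpha&\ba\\ \bb&\beta\end{pmatrix}
\begin{pmatrix}\alpha'&\ba'\\ \bb'&\beta'\end{pmatrix}
=\begin{pmatrix}\alpha\alpha'+\ba\cdot\bb'&\alpha\ba'+\beta'\ba-\bb\times\bb'\\
\alpha'\bb+\beta\bb'+\ba\times\ba'&\beta\beta'+\bb\cdot\ba'\end{pmatrix},
\end{equation}
and the norm is $\nu=\alpha\beta-\ba\cdot\bb$. Conjugation $v\mapsto\bar v$ interchanges $\alpha,\beta$ and negates $\ba,\bb$. We call an element \emph{null} if it is nonzero and has norm zero. For null elements $v$ and $s$, put
\[
E(v)=\{t\in\OO:vt=0\},\qquad F(s)=\{w\in\OO:ws=0\}.
\]
We take the following description of the isotropic subspaces of $\OO$ from van der Blij and Springer~\cite{vdBS}. It is valid over both $k$ and $\bar k$.

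\begin{lemma}\label{lem:triality}
Let $v,w$ be null.
\begin{enumerate}
\item We have $E(v)=\bar v\OO$ and $F(v)=\OO\bar v$, and these are totally isotropic subspaces of dimension $4$. Any totally isotropic subspace of dimension $3$ lies in $u\OO$ for some null $u$.
\item Suppose that $v,w$ are linearly independent. Then $E(v)\cap E(w)$ and $F(v)\cap F(w)$ have dimension $2$ if $v,w$ are orthogonal, and are zero otherwise.
\item The space $v\OO\cap\OO w$ is spanned by $vw$ if $vw\neq0$, and has dimension $3$ if $vw=0$.
\end{enumerate}
\end{lemma}

We now choose a linear map $\iota:k^7\to\OO$ such that $Q=\nu\circ\iota$. There are two cases.

\medskip\noindent
\underline{Case I: $Q$ vanishes on no $4$-dimensional subspace of $k^7$.}
By \eqref{eq:hyp}, the form $Q$ lies in an ideal generated by four linear forms. It is therefore a sum of four products of two linear forms, which is to say that $\iota$ exists. Any choice will do.

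\medskip\noindent
\underline{Case II: $Q$ vanishes on a $4$-dimensional subspace of $k^7$.}
Here $Q$ is singular, so that $Z=\emptyset$. It has rank $6$ and is hyperbolic modulo its radical. We choose $\iota$ so that its kernel is the radical and its image is the space $V_6\subset\OO$ of matrices with zero diagonal.

\medskip

In either case the kernel of $\iota$ lies in the radical of $Q$. Hence $\iota(\x)$ is null whenever $\x$ represents a point $x\in X(\bar k)$. For such $x$, and for null $s$, we define
\[
E_x=E(\iota(\x)),\qquad \Pi_s=\iota^{-1}(F(s)),\qquad C_s=X\cap\PP(\Pi_s).
\]
The space $\Pi_s$ has dimension at least $3$ and $Q$ vanishes on it. Thus $C_s$ is cut out in $\PP(\Pi_s)$ by $Q'$ alone. Every nonzero element of $E_x$ is null, and
\begin{equation}\label{eq:incidence}
x\in C_s\iff s\in E_x.
\end{equation}
We say that a null element $s$ is \emph{regular} if $\dim\Pi_s=3$. In Case I every null $s\in\OO$ is regular.

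Case II needs some more notation. Let $e$ and $f$ be the diagonal matrices with $(\alpha,\beta)=(1,0)$ and $(0,1)$, respectively. Then $\OO=\OO^+\oplus\OO^-$, where $\OO^+=E(f)$ and $\OO^-=E(e)$ consist of the matrices supported on the top and bottom row, respectively. Write $s=s_++s_-$ accordingly, so that $\|s\|=\max\{\|s_+\|,\|s_-\|\}$. An inspection of \eqref{eq:zorn} shows that
\begin{equation}\label{eq:split}
vs=0\iff vs_+=vs_-=0\qquad(v\in V_6).
\end{equation}
Therefore $E_x=E_x^+\oplus E_x^-$, where $E_x^\pm=E_x\cap\OO^\pm$. Both summands have dimension $2$, by Lemma~\ref{lem:triality}(2). If $s\in E_x$ has $s_+\neq0$ and $s_-\neq0$, then $\Pi_s=\iota^{-1}(F(s_+)\cap F(s_-))$, and the same lemma shows that $s$ is regular. If instead $s\in\OO^+$ is nonzero, then $f\in F(s)\subset f^\perp=V_6\oplus kf$, so that $F(s)=kf\oplus\iota(\Pi_s)$. In this situation $\Pi_s$ has dimension $4$, and it determines $s$ up to a scalar. The same is true for nonzero $s\in\OO^-$.

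\subsection{Planes of small height}

\begin{lemma}\label{lem:height}
Let $x\in X(k)$. Then $H(E_x)\asymp H(x)^2$, and $E_x$ is spanned by vectors $s\in\fo^8$ with $\|s\|\ll H(x)$. In Case II we also have $H(E_x^\pm)\asymp H(x)$.
\end{lemma}

\begin{proof}
The assertion about spanning vectors follows from (H1) and the identity $E(v)=\bar v\OO$.

The spaces $E(v)$ form a vector bundle $\mathcal{E}$ of rank $4$ on the quadric $\nu=0$ in $\PP^7$, namely one of its spinor bundles. The Picard group of this quadric is generated by $\mathcal{O}(1)$, so that $\det\mathcal{E}=\mathcal{O}(-m)$ for some $m\in\ZZ$. Left multiplication by $v$ gives an exact sequence
\[
0\longrightarrow\mathcal{E}\longrightarrow\mathcal{O}^{8}\longrightarrow\mathcal{E}'(1)\longrightarrow0,
\]
in which $\mathcal{E}'$ has fibres $v\OO=E(\bar v)$. Being the pull-back of $\mathcal{E}$ by a linear automorphism, $\mathcal{E}'$ also has determinant $\mathcal{O}(-m)$. It follows that $m=2$. Thus the Pl\"ucker line bundle pulls back to $\mathcal{O}(2)$ under $v\mapsto E(v)$, and the functoriality of heights gives $H(E_x)\asymp H(x)^2$.

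In Case II we restrict to the smooth quadric $\nu=0$ in $\PP(V_6)$, whose Picard group is again generated by $\mathcal{O}(1)$. There $\mathcal{E}=\mathcal{E}^+\oplus\mathcal{E}^-$, with $\det\mathcal{E}^\pm=\mathcal{O}(-m_\pm)$ and $m_++m_-=2$. Neither of the two associated maps to a Grassmannian is constant, since otherwise some $F(s)$ would contain all the null vectors of $V_6$, and these span $V_6$. Hence $m_\pm\geq1$, and so $m_+=m_-=1$.
\end{proof}

Let $\cS(S)$ be the set of regular $s\in\fo^8$ with $\|s\|\leq S$. For $x\in X(k)$, put
\[
r(x;S)=\#\bigl(E_x\cap\cS(S)\bigr).
\]

\begin{lemma}\label{lem:siegel}
We have $\#\cS(S)\ll S^{6+\ve}$ for $S\geq1$. Moreover, there is a constant $c\geq1$ such that
\[
1\leq r(x;S)\leq n(E_x;S)\leq4r(x;S),
\]
whenever $x\in X(k)$ and $S\geq cH(x)^{1/2}$.
\end{lemma}

\begin{proof}
The equation $\nu(s)=0$ is a linear relation between four products of two coordinates. It has $O(S^4)$ solutions in which all four products vanish. If one of them is nonzero, then its value is determined by the other six coordinates. This leaves $O(S^\ve)$ choices for its two factors, by the divisor bound for ideals and Dirichlet's unit theorem.

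By Lemmas~\ref{lem:lattice}(2) and~\ref{lem:height}, we can choose $c$ so that $n(E_x;S)\geq2$ in Case I, and so that $n_\pm=n(E_x^\pm;S)\geq2$ in Case II. In Case I we have $r(x;S)=n(E_x;S)-1$. In Case II we have $r(x;S)=(n_+-1)(n_--1)$ and $n(E_x;S)=n_+n_-$. The stated inequalities follow.
\end{proof}

\subsection{Singular conics through a point}

For $x\in X(\bar k)$, let $\Sigma_x\subset\PP(E_x)$ be the set of $[s]$ such that $C_s$ contains a line through $x$ over $\bar k$. The pairs $(x,[s])$ with $[s]\in\Sigma_x$ form a closed subset of $X\times\PP^7$, because the variety of lines on $X$ is projective. Hence there is an integer $D\geq1$, independent of $x$, such that $\Sigma_x$ is cut out in $\PP^7$ by forms of degree $D$.

Over $\bar k$, every point of a singular conic, of a plane, or of a quadric of dimension at least $2$ lies on a line contained in that variety. Consequently,
\begin{equation}\label{eq:smooth}
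\text{if $[s]\in\PP(E_x)\setminus\Sigma_x$, then $s$ is regular and $C_s$ is a smooth conic.}
\end{equation}
The next result shows that $\Sigma_x$ seldom contains a plane defined over $k$.

\begin{lemma}\label{lem:noplane}
Let $x\in U(k)$ and let $W\subset E_x$ be a $k$-subspace with $\dim W\geq3$ and $\PP(W)\subset\Sigma_x$. Then $\dim W=3$ and we are in Case II. If moreover $W=ks_1\oplus E_x^\mp$ with $s_1\in E_x^\pm$, then $x$ is a singular point of the quadric surface $C_{s_1}$.
\end{lemma}

\begin{proof}
We work over $\bar k$. The lines of $X$ through $x$ lie in the embedded tangent space at $x$, and are parametrised by the common zero locus $\mathcal{L}$ of two quadratic forms on $\PP^3$. If $\dim\mathcal{L}\geq2$ then $X$ would contain a threefold of degree at most $2$. Hence $\dim\mathcal{L}\leq1$.

For $\ell\in\mathcal{L}$, put $E_\ell=\bigcap_{y\in\ell}E_y$. As $\iota$ maps $\ell$ isomorphically onto a line in the quadric $\nu=0$, Lemma~\ref{lem:triality}(2) gives $\dim E_\ell=2$. By \eqref{eq:incidence} we have
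\[
\Sigma_x=\bigcup_{\ell\in\mathcal{L}}\PP(E_\ell).
\]
Thus $\dim\Sigma_x\leq2$ and $\dim W=3$. Let $\mathcal{L}_W$ be the set of $\ell\in\mathcal{L}$ with $E_\ell\subset W$. For any other $\ell$, the line $\PP(E_\ell)$ meets $\PP(W)$ in a single point. Since the plane $\PP(W)$ is covered, $\mathcal{L}_W$ must be infinite.

If $\ell,\ell'\in\mathcal{L}_W$, then $E_\ell$ and $E_{\ell'}$ have a nonzero vector $s$ in common. Both lines then lie in $\PP(\Pi_s)$, so they are orthogonal for $Q$. It follows that $Q$ vanishes on the linear span $P\subset\PP^6$ of the lines in $\mathcal{L}_W$. This span is defined over $k$, because $\mathcal{L}_W$ is Galois stable. If $P$ were a plane then it would lie in $X$, since it contains infinitely many lines of $X$. This is ruled out by the assumption $x\notin Z$. Hence $\dim P\geq3$, and we are in Case II.

For the last assertion we may suppose that $W=ks_1\oplus E_x^-$, by symmetry. Let $\ell\in\mathcal{L}_W$ and let $s,s'$ be a basis of $E_x^-$. If $E_\ell$ were equal to $E_x^-$, then $F(s)\cap F(s')$ would contain $e$, as well as the $2$-dimensional subspace of $V_6$ corresponding to $\ell$. This contradicts Lemma~\ref{lem:triality}(2). By \eqref{eq:split}, the space $E_\ell$ is the sum of its intersections with $\OO^+$ and $\OO^-$, so it must contain $s_1$. Thus every $\ell\in\mathcal{L}_W$ lies on $C_{s_1}$. These lines pass through $x$ and are not coplanar, which is impossible at a smooth point of a surface.
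\end{proof}

\section{Covering by planes: the main estimates}\label{sec:main}

For $B,S\geq1$, we introduce the incidence sum
\begin{equation}\label{eq:I}
I(B,S)=\sum_{s\in\cS(S)}M(C_s\setminus Z;B)=\sum_{\substack{x\in U(k)\\ H(x)\leq B}}\frac{B}{H(x)}\,r(x;S),
\end{equation}
where the two expressions agree by \eqref{eq:incidence}. With $c$ as in Lemma~\ref{lem:siegel}, we put
\[
I(B)=I(B,cB^{1/2})=I_0(B)+I_1(B).
\]
Here $I_0(B)$ is the contribution from those $s$ for which $C_s$ is a smooth conic, and $I_1(B)$ is the rest. All three functions are non-decreasing. By (H1), the set $Z$ has $O(B^3)$ points of height at most $B$. Hence Lemma~\ref{lem:siegel} gives
\begin{equation}\label{eq:NI}
N(X,B)\leq I(B)+O(B^3).
\end{equation}

\subsection{Points on planes}

When we move along a curve to points of smaller height, we may land in $Z$. To allow for this, let $J(B,S)$ be the sum of $B/H(x)$ over the pairs $(x,s)\in Z(k)\times\cS(S)$ such that $H(x)\leq B$ and such that $x$ lies on a geometric irreducible component of $C_s$ which is not contained in $Z$.

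\begin{lemma}\label{lem:J}
For $B,S\geq1$, we have $J(B,S)\ll BS^4\log 2S$.
\end{lemma}

\begin{proof}
We may assume that $Z\neq\emptyset$, so that $Q$ is nonsingular and $\iota$ is injective. It suffices to treat the points $x$ on a single plane $\PP(\Pi)\subset X$ defined over $k$. By Lemma~\ref{lem:triality}(1), there is a fixed null $u\in\OO$ such that $\iota(\Pi)\subset u\OO$. Each pair $(x,s)$ to be counted then satisfies
\[
\iota(\x)\in u\OO\cap\OO\bar s.
\]

Suppose first that $u\bar s\neq0$. By Lemma~\ref{lem:triality}(3), the vector $\iota(\x)$ is proportional to $u\bar s$, whence $H(x)\ll S$. For such $x$, Lemmas~\ref{lem:lattice}(3) and~\ref{lem:height} give $n(E_x;S)\ll S^4/H(x)^2$. These pairs therefore contribute
\[
\ll BS^4\sum_{\substack{x\in\PP(\Pi)(k)\\ H(x)\ll S}}\frac{1}{H(x)^3}\ll BS^4\log2S.
\]

Now suppose that $u\bar s=0$. There are $O(S^4)$ such $s$, as $\bar s$ lies in the fixed space $E(u)$. Both $\iota(\Pi)$ and $u\OO\cap F(s)$ are hyperplanes in $u\OO$, and so $\dim(\Pi\cap\Pi_s)\geq2$. If $\PP(\Pi_s)\subset X$ then $C_s\subset Z$, and $s$ contributes nothing. Otherwise $\ell=\PP(\Pi\cap\Pi_s)$ is a line in $Z$ that passes through $x$, and $C_s=\ell\cup\ell'$ for some line $\ell'$. For the pair to be counted we need $\ell'\not\subset Z$ and $x\in\ell'$. Thus $x$ is the unique point of $\ell\cap\ell'$, and $s$ contributes at most $B$.
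\end{proof}

For the remainder of this section we take $1\leq R\leq B$, and we write
\[
S=cB^{1/2},\qquad S'=S/R^{1/2}=c(B/R)^{1/2}.
\]
By Lemmas~\ref{lem:siegel} and~\ref{lem:J}, we have
\begin{equation}\label{eq:small}
\#\cS(S)+J(B/R,S)\ll B^{3+\ve}.
\end{equation}

\subsection{Smooth conics}

\begin{lemma}\label{lem:I0}
Let $\ve>0$. For $1\leq R\leq B$, we have
\[
I_0(B)\ll B^\ve\bigl(RB^3+R^3I(B/R)\bigr).
\]
\end{lemma}

\begin{proof}
The space $\Pi_s$ is the kernel of a matrix whose entries are linear in $s$. Hence $H(\Pi_s)\leq(2B)^{O(1)}$ for $s\in\cS(S)$. We apply Lemma~\ref{lem:conic} to each smooth conic $C_s\not\subset Z$ and sum over $s$. This yields
\begin{equation}\label{eq:I0}
I_0(B)\ll B^\ve R\bigl(\#\cS(S)+J(B/R,S)+I(B/R,S)\bigr).
\end{equation}
If $H(x)\leq B/R$ then $S'\geq cH(x)^{1/2}$, so that Lemmas~\ref{lem:lattice}(1) and~\ref{lem:siegel} give
\[
r(x;S)\leq n(E_x;S)\ll R^2n(E_x;S')\ll R^2r(x;S').
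\]
Thus $I(B/R,S)\ll R^2I(B/R)$, by the second expression in \eqref{eq:I}. We insert this and \eqref{eq:small} into \eqref{eq:I0}, and redefine $\ve$.
\end{proof}

\subsection{Singular conics}

In the next estimate it is essential that the last term carries no factor $B^\ve$.

\begin{lemma}\label{lem:I1}
Let $\ve>0$ and put $c_1=(1+4D^2)^{2d}$. For $1\leq R\leq B$, we have
\[
I_1(B)\ll R^2B^{3+\ve}+R^2I_0(c_1B)+R^3I(B/R).
\]
\end{lemma}

\begin{proof}
Let $s\in\cS(S)$ be such that $C_s$ is not a smooth conic. If $C_s$ is a plane then it lies in $Z$. Otherwise $C_s(k)$ is a single point, or else the set of rational points on one or two lines defined over $k$. We apply Lemma~\ref{lem:line} to those of these points and lines that are not contained in $Z$. Summing over $s$, we find that
\[
I_1(B)\ll R^2\bigl(\#\cS(S)+J(B/R,S)+I(B/R,S)\bigr).
\]
In view of \eqref{eq:I} and \eqref{eq:small}, it is now enough to prove that
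\begin{equation}\label{eq:three}
\sum_{\substack{x\in U(k)\\ H(x)\leq B/R}}\frac{B}{RH(x)}\,n(E_x;S)\ll R\,I(B/R)+I_0(c_1B)+B^3.
\end{equation}
Let $W_x$ be the $k$-span of the vectors counted by $n(E_x;S)$. We divide the points $x$ into three classes, which will account for the three terms on the right.

\medskip\noindent
\underline{The case $\dim W_x\leq2$.}
We apply Lemma~\ref{lem:lattice}(1) to $W_x$ rather than to $E_x$. Together with Lemma~\ref{lem:siegel}, this gives
\[
n(E_x;S)=n(W_x;S)\ll R\,n(W_x;S')\leq R\,n(E_x;S')\ll R\,r(x;S').
\]
These points contribute $O(R\,I(B/R))$ to \eqref{eq:three}.

\medskip\noindent
\underline{The case $\dim W_x\geq3$ and $\PP(W_x)\not\subset\Sigma_x$.}
There is a form $G$ of degree $D$ that vanishes on $\Sigma_x$ but not on $W_x$. Choose a basis $s_1,\dots,s_j$ of $W_x$ among the vectors counted by $n(E_x;S)$. A nonzero polynomial of degree $D$ cannot vanish on all of $\{0,\dots,D\}^j$. Hence there is a vector $s^*=\sum m_is_i$, with integers $0\leq m_i\leq D$, such that $G(s^*)\neq0$.

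For any $s$ counted by $n(E_x;S)$, the polynomial $G(s+ms^*)$ in $m$ has degree $D$ and leading coefficient $G(s^*)$. We can therefore choose $m\in\{0,\dots,D\}$ so that $t=s+ms^*$ satisfies $G(t)\neq0$. Then $t\in E_x\cap\fo^8$ and $\|t\|\leq(1+4D^2)^dS=c(c_1B)^{1/2}$. By \eqref{eq:smooth}, the vector $t$ is regular and $C_t$ is a smooth conic. Each $t$ arises from at most $D+1$ vectors $s$. These points therefore contribute $O(I_0(c_1B))$ to \eqref{eq:three}.

\medskip\noindent
\underline{The case $\dim W_x\geq3$ and $\PP(W_x)\subset\Sigma_x$.}
By Lemma~\ref{lem:noplane}, we are in Case II and $\dim W_x=3$. If $s$ is counted by $n(E_x;S)$, then so are $s_+$ and $s_-$. Hence $W_x$ is the sum of its intersections with $\OO^+$ and $\OO^-$, and by symmetry we may assume that $W_x=ks_1\oplus E_x^-$, with $s_1\in E_x^+$.

Since $W_x\neq E_x$, Lemma~\ref{lem:height} implies that $H(x)\gg S$. The space $E_x^-$ is spanned by integral vectors $t$ with $\|t\|\leq S$, so that Lemmas~\ref{lem:lattice}(3) and~\ref{lem:height} give $n(E_x^-;S)\ll S^2/H(x)\ll S$. Therefore
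\[
n(E_x;S)\ll S\,\#\{t\in ks_1\cap\fo^8:0<\|t\|\leq S\}.
\]
By Lemma~\ref{lem:noplane}, the point $x$ is singular on the quadric surface $C_t$, for each such $t$. The contribution to \eqref{eq:three} is thus
\begin{equation}\label{eq:cones}
\ll S\sum_{\substack{t\in\OO^+\cap\fo^8\\ 0<\|t\|\leq S}}\ \sum_{\substack{x\in(\operatorname{Sing}C_t)(k)\\ S\ll H(x)\leq B}}\frac{B}{H(x)}.
\end{equation}
As $Z=\emptyset$ in Case II, the restriction of $Q'$ to $\Pi_t$ has rank at least $2$. If the rank is at least $3$ then $C_t$ has at most one singular point, and the inner sum is $O(B/S)$. There are $O(S^4)$ vectors $t$, and so these terms contribute $O(BS^4)$.

If the rank is $2$ then $\PP(\Pi_t)$ is spanned by two of the finitely many planes of $X_{\bar k}$, and $\operatorname{Sing}C_t$ is their line of intersection. The inner sum is then $O(B^2)$. Since $\Pi_t$ determines $t$ up to a scalar, there are $O(S)$ such vectors $t$, and they contribute $O(B^2S^2)$. Thus \eqref{eq:cones} is $O(BS^4+B^2S^2)=O(B^3)$, which establishes \eqref{eq:three}.
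\end{proof}

\section{Covering by planes: conclusion}\label{sec:end}

We shall apply Lemma~\ref{lem:I0} with $R$ a small power of $B$, and Lemma~\ref{lem:I1} with $R$ a large constant.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\delta\in(0,1)$ and take $\ve=\delta^2/4$ in the results of Section~\ref{sec:main}. Put
\[
\Phi(B)=\sup_{1\leq A\leq B}\frac{I(A)}{A^{3+\delta}}.
\]
This function is finite and non-decreasing. By \eqref{eq:NI}, it suffices to show that it is bounded.

Suppose that $B^{\delta/2}\geq c_1$. We apply Lemma~\ref{lem:I0} with $c_1B$ in place of $B$, and with $B^{\delta/2}$ in place of $R$. Since $c_1B^{1-\delta/2}\leq B$, we obtain
\[
I_0(B)\leq I_0(c_1B)\ll B^{3+\delta/2+\ve}+B^{3\delta/2+\ve}\,\Phi(B)\,B^{(1-\delta/2)(3+\delta)}
\ll B^{3+\delta}\bigl(1+B^{-\delta^2/4}\Phi(B)\bigr).
\]
We combine this with Lemma~\ref{lem:I1}. It follows that there is a constant $\kappa\geq1$, depending only on $k$, $X$ and $\delta$, such that
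\[
\frac{I(B)}{B^{3+\delta}}\leq \kappa R^2+\kappa\bigl(R^2B^{-\delta^2/4}+R^{-\delta}\bigr)\Phi(B),
\]
for all $1\leq R\leq B$. Take $R=(4\kappa)^{1/\delta}$. Then choose $B_1\geq R$ so large that $B_1^{\delta/2}\geq c_1$ and $\kappa R^2B_1^{-\delta^2/4}\leq\frac14$. For $B_1\leq A\leq B$ we now have
\[
\frac{I(A)}{A^{3+\delta}}\leq \kappa R^2+\tfrac12\Phi(A)\leq \kappa R^2+\tfrac12\Phi(B).
\]
Hence $\Phi(B)\leq\Phi(B_1)+\kappa R^2+\frac12\Phi(B)$, and so $\Phi(B)\leq2\Phi(B_1)+2\kappa R^2$ for all $B\geq B_1$. As $\delta$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In each part we verify \eqref{eq:hyp}. Suppose first that $X$ contains the line spanned by $\x,\y\in k^7$. The four linear equations
\[
\z\cdot\nabla Q_i(\x)=\z\cdot\nabla Q_i(\y)=0\qquad(i=1,2)
\]
define a subspace of dimension at least $3$. They therefore have a solution $\z\in k^7$ that is independent of $\x$ and $\y$. Some nonzero form in the pencil vanishes at $\z$, and this form vanishes on the span of $\x,\y,\z$. This proves (1).

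For (2), take any nonsingular $Q\in kQ_1+kQ_2$. At a finite place $v$, it is the orthogonal sum of two hyperbolic planes and a ternary form. The ternary form is isotropic for all $v$ outside a finite set $\Omega$. For $v\in\Omega$ it becomes isotropic over any quadratic field extension of $k_v$, since such an extension splits the quaternion division algebra. By weak approximation there is a totally imaginary quadratic extension $k_0/k$ in which no place of $\Omega$ splits. Then $Q$ has Witt index $3$ over every completion of $k_0$. By the Hasse--Minkowski theorem it has Witt index $3$ over $k_0$, and hence over every $K\supset k_0$. We may now apply Theorem~\ref{thm:main} to $X_K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} V. V. Batyrev and Yu. I. Manin, Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques. \emph{Math. Ann.} \textbf{286} (1990), 27--43.

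\bibitem{Birch} B. J. Birch, Forms in many variables. \emph{Proc. Roy. Soc. London Ser. A} \textbf{265} (1962), 245--263.

\bibitem{vdBS} F. van der Blij and T. A. Springer, Octaves and triality. \emph{Nieuw Arch. Wisk. (3)} \textbf{8} (1960), 158--169.

\bibitem{Br} T. D. Browning, Counting rational points on diagonal quadratic surfaces. \emph{Q. J. Math.} \textbf{54} (2003), 11--31.

\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, Counting rational points on quadric surfaces. \emph{Discrete Anal.} (2018), Paper No. 15.

\bibitem{BS} T. D. Browning and E. Sofos, Counting rational points on quartic del Pezzo surfaces with a rational conic. \emph{Math. Ann.} \textbf{373} (2019), 977--1016.

\bibitem{BSJ} T. D. Browning and M. Swarbrick Jones, Counting rational points on del Pezzo surfaces with a conic bundle structure. \emph{Acta Arith.} \textbf{163} (2014), 271--298.

\bibitem{BV} T. D. Browning and M. Verzobio, Towards linear growth for biprojective hypersurfaces of small dimension. Preprint, 2026, arXiv:2610.13163.

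\bibitem{CT} J.-L. Colliot-Th\'el\`ene, Retour sur l'arithm\'etique des intersections de deux quadriques, avec un appendice par A. Kuznetsov. \emph{J. reine angew. Math.} \textbf{806} (2024), 147--185.

\bibitem{Cook} R. J. Cook, Simultaneous quadratic equations. \emph{J. London Math. Soc. (2)} \textbf{4} (1971), 319--326.

\bibitem{HP6} \emph{Intersections of two quadrics in $\mathbf{P}^5$ and $\mathbf{P}^6$}. Preprint, 2026, arXiv:2612.12782.

\bibitem{KY} W. Kim and K. Yeon, On systems of quadratic forms in many variables. Preprint, 2026, arXiv:2611.40098.

\bibitem{Lang} S. Lang, \emph{Algebraic number theory}, 2nd ed. Springer, 1994.

\bibitem{LRMV} J. Li, S. L. Rydin Myerson and P. Vishe, A two-dimensional delta symbol method and its application to pairs of quadratic forms. Preprint, 2024, arXiv:2411.11355.

\bibitem{Molla} E. A. Molla, Pairs of quadrics in eleven variables over number fields. Preprint, 2026, arXiv:2611.03085.

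\bibitem{Munshi} R. Munshi, Pairs of quadrics in 11 variables. \emph{Compos. Math.} \textbf{151} (2015), 1189--1214.

\bibitem{Peyre} E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano. \emph{Duke Math. J.} \textbf{79} (1995), 101--218.

\bibitem{Reid} M. Reid, \emph{The complete intersection of two or more quadrics}. Ph.D. thesis, University of Cambridge, 1972.

\bibitem{Sal} P. Salberger, Counting rational points on projective varieties. \emph{Proc. London Math. Soc.} \textbf{126} (2023), 1092--1133.

\bibitem{Schmidt} W. M. Schmidt, On heights of algebraic subspaces and diophantine approximations. \emph{Ann. of Math.} \textbf{85} (1967), 430--472.

\bibitem{Serre} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed. Vieweg, 1997.

\end{thebibliography}

\end{document}
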